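\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{dfn}{Definition}[section]
\newtheorem{theorem}[dfn]{Theorem}
\newtheorem{lemma}[dfn]{Lemma}
\newtheorem{corollary}[dfn]{Corollary}
\def\C{{\mathcal C}}
\def\E{{\mathcal E}}
\def\A{{\mathcal A}}
\def\Pr{{\mathbb P}}

\begin{document}
\title{A polylogarithmic flow gap for edge-disjoint paths in graphs with no edge-cut of order three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Given a list of pairs of vertices in a graph, let $\nu$ be the largest number of pairs that can be joined by edge-disjoint paths.
Multicommodity flows give an upper bound $\nu^*$, which can exceed $\nu$ by a factor of order $\sqrt n$ on instances of size $n$.
We prove that edge-cuts of order 3 are responsible for all large gaps: if the graph has no such cut, then $\nu\ge \nu^*/(\log n)^{c}$ for an absolute constant $c$.
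In particular, this holds for all Eulerian graphs and all 4-edge-connected graphs.
Polylogarithmic bounds were known when these graphs are also planar, and for graphs of edge-connectivity $\Omega(\log^5 n)$.
Some power of $\log n$ must be lost, even for Eulerian graphs.
As applications, we obtain an approximate min-max theorem for integral multiflows and multicuts, and show that the natural cut condition for a clique immersion is sufficient up to a polylogarithmic factor.
\end{abstract}

\section{Introduction}

Graphs are finite and may have parallel edges; loops are deleted whenever they arise.
Logarithms are to base 2.
An {\it $H$-immersion} in a graph $G$ consists of an injection from $V(H)$ to $V(G)$ and edge-disjoint paths in $G$, one for each edge of $H$, joining the images of its ends.
Once the injection is prescribed, finding an immersion is the edge-disjoint paths problem.

Robertson and Seymour \cite{rs} solved this problem for any fixed number of pairs.
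When the number of pairs is unrestricted, the standard tool is the multicommodity flow relaxation.
It overestimates the number of pairs that can be joined by a factor of at most $O(\sqrt{|V(G)|})$ \cite{cks2}, and this is attained by a wall in which every two requested paths must cross \cite{gvy2}.
The obstruction is topological: edge-disjoint paths cannot cross at a vertex of degree three.

There are three known ways around this example that concern us.
The first is to let paths share edges.
After work of Raghavan and Thompson \cite{rt}, Andrews \cite{a} and Chuzhoy \cite{c}, it was proved by Chuzhoy and Li \cite{cl} that the gap is polylogarithmic if every edge may be used twice.
The second is to assume high connectivity.
Rao and Zhou \cite{rz} proved a polylogarithmic bound, with no shared edges, for graphs of edge-connectivity $\Omega(\log^5|V(G)|)$.
The third is to stay in the plane and forbid vertices and cuts of order three.
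Kleinberg \cite{k} obtained a polylogarithmic bound for Eulerian planar graphs, and Kawarabayashi and Kobayashi \cite{kk1} improved it and treated 4-edge-connected planar graphs as well.
To our knowledge, no subpolynomial bound was known for general Eulerian graphs, or for general graphs of any constant edge-connectivity.

The structure theory of immersions suggests that neither planarity nor high connectivity should be needed.
For a fixed graph $H$, topological obstructions to an $H$-immersion disappear in 4-edge-connected graphs \cite{cdks,kk2,l1}.
Liu \cite{l2} proved a global form of this: an $H$-immersion free graph with no edge-cut of order 3 is built from pieces that nearly fail the degree condition for containing $H$.
The error terms in these results depend on $H$.
This paper concerns the case in which the number of requested paths may be as large as the graph itself.

\subsection{Main result}

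\begin{dfn}
{\rm Let $G$ be a graph with a list of $k$ pairs of vertices.
We write $\nu$ for the largest number of entries of the list that can be joined by pairwise edge-disjoint paths.
A {\it fractional routing} gives, for each entry, nonnegative weights to the paths joining its two vertices, so that each entry has total weight at most 1 and each edge lies on paths of total weight at most 1.
We write $\nu^*$ for the largest total weight of a fractional routing.}
\end{dfn}

Clearly $\nu\le\nu^*$.
Our main theorem is an approximate converse.

\begin{theorem}\label{main}
There exists a constant $c$ such that the following holds.
Let $G$ be a graph with no edge-cut of order exactly 3, with a list of $k$ pairs of distinct vertices, and let $n=|E(G)|+k\ge4$.
Then
$$\nu\ \ge\ \frac{\nu^*}{(\log n)^{c}}.$$
\end{theorem}

The wall shows that the assumption on edge-cuts cannot be dropped.
Doubling every edge makes any graph Eulerian, so Theorem \ref{main} contains a polylogarithmic bound for routing with each edge used at most twice.
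By the same doubling, the examples in \cite{acgktz} show that a factor $(\log n)^{\Omega(1)}$ is unavoidable.

Our exponent $c$ is very large, and our bound is in terms of $n$, whereas that of \cite{cl} is in terms of $k$.
We prove that the paths exist; we do not give a polynomial time algorithm that finds them.

\subsection{Applications}

Since $\nu^*$ is computable in polynomial time, the following is immediate.

\begin{corollary}
In Eulerian graphs and in 4-edge-connected graphs, the number $\nu$ can be approximated within a factor $(\log n)^c$ in polynomial time.
\end{corollary}

The next consequence is a packing and covering statement, which also fails for walls.

\begin{corollary}\label{multicut}
There exists a constant $c$ such that the following holds for $G$, the pairs and $n$ as in Theorem \ref{main}.
If $\tau$ is the least number of edges whose deletion separates every pair, then $G$ has at least $\tau/(\log n)^c$ edge-disjoint paths, each joining one of the pairs.
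\end{corollary}

If $T$ is the set of branch vertices of a clique immersion, then every edge-cut $[A,B]$ has order at least $|A\cap T||B\cap T|$.
This condition is nearly sufficient.

\begin{corollary}\label{clique}
There exists a constant $c$ such that the following holds.
Let $G$ be a graph with $n\ge4$ edges and no edge-cut of order 3.
Let $T$ be a nonempty set of vertices such that every edge-cut $[A,B]$ has order at least $|A\cap T||B\cap T|$.
Then $G$ contains a $K_s$-immersion with branch vertices in $T$ for some $s\ge|T|/(\log n)^c$.
\end{corollary}

\subsection{Proof sketch and organization}

We first reduce to the case that the ends of the pairs are well-linked.
We then partition the graph into cells with polylogarithmic boundaries, so that the number of edges between cells is as small as possible.
The partitioning tools, which follow \cite{a,cks1,c}, are in Section \ref{sec:part}.

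This partition has two useful properties.
First, a cell with a large enough boundary can carry many paths in any pattern, provided that their entry points are not too concentrated.
This is proved in Section \ref{sec:thorns}, and it is the only place where the assumption on edge-cuts is used.
The idea that such an assumption forces a clique minor in the line graph comes from \cite{kk2,l1}.
We need a polynomial bound, inside a cell whose boundary destroys the assumption.
We obtain it by finding a flat wall with many more bricks than the cell has boundary edges.

Second, the minimality forces all small sets of cells to expand.
In Section \ref{sec:expand} we prove a routing theorem for graphs with this property.
We group their vertices around large expanders, contract the groups, and keep a sparse random set of edges.
The result is connected enough for the theorem of Rao and Zhou.
Each path that it provides is then repaired inside the groups by random walks, routed through random intermediate vertices as in \cite{vb}.

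We prove Theorem \ref{main} in Section \ref{sec:main}, and Corollaries \ref{multicut} and \ref{clique} in Section \ref{sec:app}.

\subsection{Definitions}

For a set $A$ of vertices, $\bar A$ is its complement and $\delta(A)$ is the set of edges between $A$ and $\bar A$.
The {\it order} of the {\it edge-cut} $[A,\bar A]$ is $|\delta(A)|$.

\begin{dfn}
{\rm A {\it network} $J$ is a graph together with a finite set $\pi(J)$ of {\it ports}, each incident with exactly one vertex.
Edges and ports are called {\it elements}.
\begin{itemize}
\item For $A\subseteq V(J)$, let $\pi(A)$ be the set of ports incident with $A$, and let $\partial(A)=\delta(A)\cup\pi(A)$.
The network $J\langle A\rangle$ consists of the induced graph $J[A]$ with the members of $\partial(A)$ as ports.
\item A {\it pairing} is a set of disjoint pairs of ports.
It is {\it routable} if there are edge-disjoint paths, one for each pair, joining the vertices of its two ports.
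$J$ is {\it universal} if every pairing is routable.
\item $J$ is {\it reduced} if $J\langle A\rangle$ is not universal for any $A$ with $|A|\ge2$.
\item $J$ is {\it 3-cut free} if no set $A$ has $\pi(A)=\emptyset$ and $|\delta(A)|=3$.
\item $J$ is {\it $\alpha$-linked} if $|\delta(A)|\ge\alpha|\pi(A)|$ whenever $|\pi(A)|\le|\pi(\bar A)|$.
It is {\it $(\alpha,\lambda)$-linked} if these sets also satisfy $|\delta(A)|\ge\min\{|\pi(A)|,\lambda\}$.
\item The {\it line graph} $L(J)$ has the elements as vertices, two being adjacent if they are incident with a common vertex.
\end{itemize}}
\end{dfn}

If $J$ is reduced or 3-cut free, then so is every $J\langle A\rangle$.

We use Chernoff's inequalities in the following form.
Let $X$ be a sum of independent random variables with values in $[0,b]$, and with mean at most $\mu$.
Then $\Pr(X\ge t)\le(e\mu/t)^{t/b}$ for $t\ge\mu$, which is at most $2^{-t/b}$ for $t\ge6\mu$.
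If instead $b=1$ and the mean is at least $\mu$, then $\Pr(X\le\mu/2)\le e^{-\mu/8}$.

\section{Well-linked partitions}\label{sec:part}

\begin{lemma}\label{partition}
Let $0<\alpha\le1/8$ and $\lambda\ge1$.
Let $J$ be a network with $b\ge1$ ports, where $8\alpha\log b\le1$.
\begin{enumerate}
\item $V(J)$ has a partition into sets $S$ such that every $J\langle S\rangle$ is connected and $\alpha$-linked, and $\sum_S|\partial(S)|\le b(1+8\alpha\log b)$.
\item $V(J)$ has a partition into sets $S$ with $\sum_S|\partial(S)|\le4\lambda b/\alpha$ such that every $J\langle S\rangle$ is connected, has at most $b$ ports, and either is $(\alpha,\lambda)$-linked or has at most $2\lambda/\alpha$ ports.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(x)=x(1+8\alpha\log x)$.
Consider a set $A$ with $p=|\pi(A)|\le b/2$ and $d=|\delta(A)|<p$.
Then $J\langle A\rangle$ and $J\langle\bar A\rangle$ have $b_1=p+d$ and $b_2=b-p+d$ ports, and $1\le b_1\le b_2<b$.
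If $d<\alpha p$, then $\log b_1\le\log b-1/2$, so
\begin{equation}\label{split}
g(b_1)+g(b_2)\le g(b)+2d(1+8\alpha\log b)-4\alpha b_1\le g(b)+4d-4\alpha p\le g(b).
\end{equation}

We use induction on $b$.
If $J$ is $\alpha$-linked, then one component contains all ports, and the components form the partition required in Statement 1.
Otherwise we split along a violating edge-cut and use (\ref{split}).

For Statement 2, let $w=2\lambda/\alpha$.
We prove the bound $w\,g(b)$, which is at most $2wb$.
If $J$ is $(\alpha,\lambda)$-linked, we take its components.
If $J$ is not $\alpha$-linked, we use (\ref{split}) and induction.
In the remaining case there is a set $A$ as above with $\alpha p\le d<\min\{p,\lambda\}$, so $b_1\le w$.
We take the components of $J[A]$, and apply induction to $J\langle\bar A\rangle$.
The sum is at most $w+w\,g(b_2)\le w\,g(b)$.
\end{proof}

\section{Thorns in 3-cut free networks}\label{sec:thorns}

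Adapting a term from \cite{l1}, we call a $K_m$-minor model in $L(J)$ a {\it $K_m$-thorns}.
So it consists of $m$ disjoint nonempty sets of elements, called {\it branches}, each connected in $L(J)$, such that any two are incident with a common vertex.
A branch {\it touches} $A$ if one of its elements is incident with $A$.
It is {\it inside} $A$ if all its elements are edges with both ends in $A$.
Note that a branch that touches $A$ and is disjoint from $\partial(A)$ is inside $A$.

We need two results about excluded minors.
Gorsky, Stamoulis, Thilikos and Wiederrecht \cite{gstw} proved that a graph with no $K_m$-minor and no $s\times s$ grid minor has tree-width $O(m^2s+m^{2304})$.
Kawarabayashi, Thomas and Wollan \cite{ktw} proved that if a graph with no $K_m$-minor contains a wall of height $O(m^{24}(m^2+r))$, with a suitable constant, then it contains a flat wall of height $r$ after deleting $O(m^{24})$ vertices.
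Together these give the following.

\begin{theorem}[\cite{gstw,ktw}]\label{flat}
There exists an integer $c_0\ge1$ such that the following holds for all integers $m\ge2$ and $r\ge1$.
If $L$ is a graph with no $K_m$-minor and with tree-width at least $m^{c_0}r$, then there are disjoint sets $Z,B\subseteq V(L)$ with $|Z|\le m^{c_0}$ and a cyclically ordered set $\Omega\subseteq B$ such that
\begin{itemize}
\item[(F1)] no vertex of $B-\Omega$ has a neighbor outside $B\cup Z$,
\item[(F2)] $L[B]$ has no two disjoint paths whose ends are four vertices of $\Omega$ alternating in the cyclic order, and
\item[(F3)] $L[B]$ contains $r$ disjoint paths (rows) and $r$ disjoint paths (columns), each meeting $\Omega$, such that every row shares a vertex outside $\Omega$ with every column.
\end{itemize}
\end{theorem}

Here $Z$ is the deleted set, $B$ is the flat side of the separation given by a flat wall of height $r+2$, and $\Omega$ is the boundary of that side.
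The rows and columns are the inner horizontal and vertical paths of the wall, extended to its pegs.

\begin{lemma}\label{four}
Let $J$ be a connected, reduced, 3-cut free network with at least one port.
Then $|\delta(A)|\ge4$ for every nonempty $A$ with $\pi(A)=\emptyset$.
\end{lemma}

\begin{proof}
Otherwise $|\delta(A)|\le2$.
Let $A'$ be the vertex-set of a component of $J[A]$, and let $v\notin A'$ have a neighbor in $A'$.
The network $J\langle A'\cup\{v\}\rangle$ is connected, and all but at most one of its ports are incident with $v$.
So it is universal, a contradiction.
\end{proof}

\begin{lemma}\label{thorns}
There exist constants $0<\varepsilon\le1/5$ and $x_0$ such that the following holds for $0<\alpha\le1/2$.
Every connected, reduced, 3-cut free, $\alpha$-linked network $J$ with $x\ge\max\{x_0,\alpha^{-5}\}$ ports has a $K_m$-thorns, where $m=\lceil x^\varepsilon\rceil$.
\end{lemma}

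\begin{proof}
Define $\varepsilon=1/(10c_0)$, and let $x_0$ be large.
Then $m^{c_0}\le x^{1/5}$.
Suppose that $L=L(J)$ has no $K_m$-minor.

\medskip\noindent{\bf Claim 1:} $L$ has tree-width at least $\alpha x/3-1$.

\noindent{\bf Proof of Claim 1:}
Otherwise there is a set $Q$ of fewer than $\alpha x/3\le x/6$ elements such that each component of $L-Q$ contains at most $x/2$ ports.
After deleting the edges in $Q$ from $J$, every component has at most $2x/3$ ports.
So some union $A$ of components has between $x/3$ and $2x/3$ ports.
Since $\delta(A)\subseteq Q$, this contradicts that $J$ is $\alpha$-linked.
$\Box$
\medskip

Hence Theorem \ref{flat} applies with $r=\lfloor x^{3/5}/4\rfloor$ and gives $Z,B,\Omega$.
For each row $i$ and column $j$, choose a common element $e_{ij}\notin\Omega$ and a vertex $v_{ij}$ of $J$ incident with it.
For $A\subseteq V(J)$, let $f(A)$ be the number of edges in $\delta(A)-(Z\cup\Omega)$ plus the number of elements of $\Omega$ incident with $A$.

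\medskip\noindent{\bf Claim 2:} Every $v_{ij}$ belongs to a set $A$ with $f(A)\le3$.

\noindent{\bf Proof of Claim 2:}
Let $K$ be the set of elements incident with $v_{ij}$ and not in $Z$.
It is a clique of $L$ containing $e_{ij}$, so $K\subseteq B$ by (F1).
Four disjoint paths in $L[B]$ from $K$ to $\Omega$ could be joined in pairs within $K$ to violate (F2).
By Menger's theorem, some set $Q$ with $|Q|\le3$ meets all paths in $L[B]$ from $K$ to $\Omega$.
By (F1), it meets all such paths in $L-Z$.
Delete the edges in $Z\cup Q$ from $J$, and let $A$ be the vertex-set of the component containing $v_{ij}$.
Then every element counted by $f(A)$ belongs to $Q$.
$\Box$
\medskip

Choose a family $\A$ of nonempty sets with $f\le3$ covering all the $v_{ij}$, with $\sum_{A\in\A}|A|$ minimum.
Since $f$ is the sum of a cut function and a nondecreasing function,
$$f(A-A')+f(A'-A)\le f(A)+f(A').$$
So if two members of $\A$ intersected, one of them could be replaced by its difference with the other.
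Hence the members of $\A$ are disjoint.
By Lemma \ref{four}, each is incident with a port or with an edge in $Z$.
Therefore $|\A|\le x+2|Z|\le3x$.

Let $A\in\A$, and follow a row from an element incident with $A$ to an element of $\Omega$.
Either we pass an edge of $\delta(A)$, or we reach an element of $\Omega$ incident with $A$.
So the row contains an element counted by $f(A)$.
Thus at most three rows, and likewise at most three columns, have an element incident with $A$.
It follows that $v_{ij}\in A$ for at most nine pairs $(i,j)$.
Hence $r^2\le27x$, which is false for large $x$.
\end{proof}

We next use thorns to route pairings.

\begin{theorem}[{\cite[Section 5]{rs}}]\label{link}
Let $L$ be a graph with a $K_m$-minor model, and let $F\subseteq V(L)$ with $|F|\le m/2$.
Assume that there is no separation $(P,Q)$ of order less than $|F|$ with $F\subseteq P$ and with some branch set contained in $Q-P$.
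Then for every partition of $F$ there are pairwise disjoint connected subgraphs of $L$, one containing each part.
\end{theorem}

\begin{lemma}\label{block}
Let $J$ be a network with a $K_m$-thorns.
Let $F$ be the set of ports of a pairing that is not routable, with $|F|\le m/2$.
Then there is a set $A$ such that $J[A]$ is connected, $|\delta(A)|<|F\cap\pi(A)|$, some branch does not touch $A$, and at most $|\delta(A)|$ branches touch $A$.
\end{lemma}

\begin{proof}
Disjoint connected subgraphs of $L(J)$ containing the pairs would give a routing.
So $L(J)$ has a separation $(P,Q)$ as in Theorem \ref{link}.
Let $A_0$ be the set of vertices incident with no element of $Q-P$.
Some branch $M$ does not touch $A_0$.
Every element incident with $\bar A_0$ lies in $Q$, so $\delta(A_0)$ and $F-\pi(A_0)$ are disjoint subsets of $P\cap Q$.
Hence $|\delta(A_0)|<|F\cap\pi(A_0)|$.
The same inequality holds for the vertex-set $A$ of some component of $J[A_0]$.
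A branch that touches $A$ also shares a vertex with $M$, so it contains an edge of $\delta(A)$.
\end{proof}

\begin{lemma}\label{hidden}
Let $J$ be a reduced network with a $K_m$-thorns.
If some branch is inside $S$, then $|\partial(S)|>m/3$.
\end{lemma}

\begin{proof}
Choose a counterexample $S$ with $|\partial(S)|$ minimum.
Every branch touches $S$, so at least $m-|\partial(S)|\ge2|\partial(S)|$ branches are inside $S$.
They form thorns in $J\langle S\rangle$.
Since $S$ contains both ends of an edge, $J\langle S\rangle$ is not universal.
Lemma \ref{block}, applied to $J\langle S\rangle$, gives a set $A\subseteq S$ such that $|\partial(S-A)|<|\partial(S)|$ and some branch is inside $S-A$.
This is a contradiction.
\end{proof}

The following is the standard bound on the number of important cuts.

\begin{theorem}[{\cite{m}; see \cite[Section 8.2]{book}}]\label{important}
Let $a,z$ be distinct vertices of a connected graph, and let $h$ be a positive integer.
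There is a family of at most $4^h$ sets $R$, with $a\in R$, $z\notin R$ and $|\delta(R)|\le h$, such that every set with these three properties that induces a connected subgraph is contained in a member of the family.
\end{theorem}

We can now describe which pairings are routable by a short list of capacity constraints.

\begin{lemma}\label{constraints}
Let $\varepsilon,x_0$ be as in Lemma \ref{thorns}, let $0<\alpha\le1/2$, and let $\lambda$ be a positive integer.
Let $J$ be a connected, reduced, 3-cut free, $(\alpha,\lambda)$-linked network with $x\ge x_0$ ports, where $\alpha x^\varepsilon\ge12\lambda$.
Then there is a set $\C$ of pairs $(C,j)$, with $C\subseteq\pi(J)$ and $j\ge\lambda$ an integer, such that the following hold.
\begin{enumerate}
\item $|C|\le24x^{1-\varepsilon}j/\alpha$ for every $(C,j)\in\C$.
\item For every $j$, at most $2x\cdot16^j$ members of $\C$ have second entry $j$.
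\item A pairing is routable if its set $F$ of ports satisfies $|F\cap C|\le j$ for every $(C,j)\in\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{thorns}, $J$ has a $K_m$-thorns with $m=\lceil x^\varepsilon\rceil$.
Let $q=\lfloor\alpha m/12\rfloor$, so $q\ge\lambda$ and $q\ge\alpha x^\varepsilon/24$.
For each branch choose a vertex that it touches.
Add a new vertex $z$, and for each branch add an edge from $z$ to its chosen vertex.
Write $\delta'$ for $\delta$ in the resulting graph; complements are still taken in $V(J)$.

\medskip\noindent{\bf Claim 1:} If $R\subseteq V(J)$ and $|\delta'(R)|\le2q$, then $|\pi(R)|<|\pi(\bar R)|$.

\noindent{\bf Proof of Claim 1:}
Otherwise $|\pi(\bar R)|\le2q/\alpha$, so $|\partial(\bar R)|\le4q/\alpha\le m/3$.
At most $2q$ branches have their chosen vertex in $R$.
Hence some branch touches $\bar R$ and is disjoint from $\partial(\bar R)$.
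It is inside $\bar R$, contradicting Lemma \ref{hidden}.
$\Box$
\medskip

Let $\C$ contain $(\pi(J),q)$.
Moreover, for each integer $j$ with $\lambda\le j\le q$ and each vertex $a$ incident with a port, apply Theorem \ref{important} to $a,z$ and $h=2j$, and put $(\pi(R),j)$ into $\C$ for every resulting set $R$.
By Claim 1, these sets have $|\pi(R)|\le2j/\alpha$.
So Statements 1 and 2 hold.

Suppose that $F$ satisfies all constraints but the pairing is not routable.
Since $|F|\le q\le m/2$, Lemma \ref{block} gives a set $A$.
Let $j=|\delta(A)|$.
Then $j<|F\cap\pi(A)|\le q$ and $|\delta'(A)|\le2j$.
By Claim 1, $A$ is the side with fewer ports.
Since $J$ is $(\alpha,\lambda)$-linked and $j<|\pi(A)|$, we have $j\ge\lambda$.
Therefore $A\subseteq R$ for some $R$ with $(\pi(R),j)\in\C$.
But then $|F\cap\pi(R)|>j$, a contradiction.
\end{proof}

\section{Disjoint paths in locally expanding graphs}\label{sec:expand}

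In this section the two vertices of a pair may coincide, in which case a trivial path joins them.
A set {\it separates} a pair if it contains one of its vertices but not the other.
We use three known theorems.

\begin{theorem}[\cite{rz}]\label{rz}
There exists a constant $c_1\ge1$ such that the following holds for $n\ge4$.
If a graph with a list of pairs has at most $n$ vertices, edges and pairs, and is $(\log n)^{c_1}$-edge-connected, then $\nu\ge\nu^*/(\log n)^{c_1}$.\footnote{Parallel edges and repeated vertices in the list can be avoided by replacing each vertex with a clique of polynomial size, in which every incident edge and every occurrence in the list has its own vertex. This keeps the connectivity, does not decrease $\nu^*$, and does not increase $\nu$.}
\end{theorem}

\begin{theorem}[\cite{ar,llr}]\label{flowcut}
If a list has $k$ pairs, $\beta\ge1$, and every set $U$ of vertices separates at most $\beta|\delta(U)|$ of them, then $\nu^*=\Omega(k/(\beta\log(k+1)))$.
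\end{theorem}

\begin{theorem}[\cite{ks}]\label{karger}
Let $d>0$, and let $s$ be a positive integer.
A graph on $N$ vertices with edge-connectivity at least $d$ has at most $N^{2s}$ unordered nontrivial edge-cuts of order at most $sd$.
\end{theorem}

We also need a weighted form of a counting argument of Wanless and Wood \cite{ww}.

\begin{lemma}\label{local}
Let $(Y_t:t\in T)$ be finitely many independent random subsets of a finite set.
Let some pairs of distinct indices be declared rivals, and assume that for every $t$, the sum of $\Pr(Y_t\cap Y_{t'}\ne\emptyset)$ over the rivals $t'$ of $t$ is at most $1/4$.
Let $\E$ be the event that the sets of any two rivals are disjoint.
Then $\Pr(\E)>0$, and $\Pr(\mathcal F\mid\E)\le2^{s}\,\Pr(\mathcal F)$ for every event $\mathcal F$ determined by $s$ of the sets.
\end{lemma}

\begin{proof}
For $I\subseteq T$, let $P(I)$ be the probability that the sets of any two rivals in $I$ are disjoint.
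We show by induction on $|I|$ that $P(I)\ge P(I-\{t\})/2$ for $t\in I$.
Summing over the rivals $t'\in I$ of $t$,
$$P(I-\{t\})-P(I)\le\sum_{t'}\Pr(Y_t\cap Y_{t'}\ne\emptyset)\,P(I-\{t,t'\})\le\tfrac14\cdot2P(I-\{t\}),$$
as required.
In particular $P(T)>0$.
If $\mathcal F$ is determined by the sets indexed by $I$, then $\Pr(\mathcal F\cap\E)\le\Pr(\mathcal F)P(T-I)\le2^{|I|}\Pr(\mathcal F)P(T)$.
\end{proof}

\begin{lemma}\label{routing}
For every $\varepsilon>0$, there exist integers $c_2$ and $\theta_0$ such that the following holds for every integer $\theta\ge\theta_0$ and $D=\theta^{c_2}$.
Let $H$ be a graph on $N\le2^\theta$ vertices with a list of $k$ pairs.
Let $\C$ be a set of pairs $(C,j)$, where $C\subseteq V(H)$ and $j\ge2$ is an integer.
Assume that
\begin{itemize}
\item[(H1)] every vertex has degree at most $\theta$ and occurs at most $\theta$ times in the list,
\item[(H2)] $|\delta(U)|\ge\min\{D,|U|/\theta\}$ whenever $|U|\le N/2$,
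\item[(H3)] every $U\subseteq V(H)$ separates at most $\theta|\delta(U)|$ pairs, and
\item[(H4)] $|C|\le\theta D^{1-\varepsilon}j$ for all $(C,j)\in\C$, and at most $64^j$ members of $\C$ have second entry $j$.
\end{itemize}
Then at least $k/D^2$ of the pairs can be joined by pairwise vertex-disjoint paths such that, for every $(C,j)\in\C$, at most $j/2$ of the paths meet $C$.
\end{lemma}

\begin{proof}
All exponents written as $O(1)$ are absolute constants, independent of $c_2$.
We take $c_2$ and $\theta_0$ sufficiently large.
By (H2), $H$ is connected, so one path suffices if $1\le k\le D^2$.
Hence we may assume that $k>D^2$, and then $N\ge2D$ by (H1).

Call a nonempty set $U$ {\it dense} if
$$|\delta(U)|<|U|\,\frac{2\theta-\log|U|}{4\theta^2}.$$
The fraction lies between $1/(4\theta)$ and $1/(2\theta)$.
So $V(H)$ is dense, and by (H2) every dense set has at least $D$ vertices.
Take a maximal family of disjoint inclusion-minimal dense sets, and call its members {\it cores}.
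Let $R$ be the set of vertices in no core.
No subset of $R$ is dense, so by (H1),
\begin{equation}\label{grow}
\text{every $U\subseteq R$ has at least $|U|/(4\theta^2)$ neighbors outside $U$.}
\end{equation}
If $Z$ is a core and $U\subseteq Z$ with $1\le|U|\le|Z|/2$, then neither $U$ nor $Z-U$ is dense.
So the number of edges between them is
\begin{equation}\label{core}
\frac{|\delta(U)|+|\delta(Z-U)|-|\delta(Z)|}2\ \ge\ \frac{|U|\log(|Z|/|U|)}{8\theta^2}\ \ge\ \frac{|U|}{8\theta^2}.
\end{equation}

\medskip\noindent{\bf Claim 1:} Every vertex $v$ has a path $Q_v$ to a core, trivial if $v\notin R$, such that each path has $\theta^{O(1)}$ vertices and each vertex lies on $\theta^{O(1)}$ of the paths.

\noindent{\bf Proof of Claim 1:}
Let $h=8\theta^3+1$ and $M=16\theta^2(h+1)$.
Given a nonempty $R'\subseteq R$, take a maximal collection of paths of length at most $h$ from distinct vertices of $R'$ to cores, using each vertex at most $M$ times.
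We show that it serves at least half of $R'$.
Repeating this at most $\theta+1$ times then proves the claim.

Suppose that the set $R''$ of unserved vertices is larger than $|R'|/2$.
Call a vertex {\it full} if it is used $M$ times.
There are at most $|R''|(h+1)/M=|R''|/(16\theta^2)$ full vertices.
Let $U_0$ consist of the vertices of $R''$ that are not full, so there are at most $|U_0|/(8\theta^2)$ full vertices.
Obtain $U_{i+1}$ from $U_i$ by adding all neighbors that are not full.
By maximality, $U_i\subseteq R$ for $i\le h$.
By (\ref{grow}), $|U_{i+1}|\ge(1+1/(8\theta^2))|U_i|$ for $i<h$.
So $|U_h|>2^\theta$, a contradiction.
$\Box$
\medskip

Put two vertices in the same {\it class} if their paths end in the same core.
Each class has at least $D$ vertices.

\medskip\noindent{\bf Claim 2:} There are $\ell=\theta^{O(1)}$ and random sets $W_v\subseteq V(H)$, for $v\in V(H)$, such that
\begin{itemize}
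\item $\sum_r\Pr(r\in W_v)\le\ell$ for every $v$, and $\sum_v\Pr(r\in W_v)\le\ell$ for every $r$, and
\item for $u,v$ in the same class, $W_u$ and $W_v$ can be coupled so that their union always contains $u,v$ and induces a connected subgraph.
\end{itemize}

\noindent{\bf Proof of Claim 2:}
In a core $Z$, consider the random walk that moves along each incident edge of $H[Z]$ with probability $1/(2\theta)$ and otherwise stays.
It is lazy and symmetric, and by (\ref{core}) its conductance is at least $1/(16\theta^3)$.
By the conductance bound for mixing \cite{sj}, there is $h'=\theta^{O(1)}$ such that all $h'$-step transition probabilities are at least $1/(2|Z|)$.

Let $Q_v$ end at $y\in Z$.
Choose $z\in Z$ uniformly, and take a walk of $h'$ steps from $y$ conditioned to end at $z$.
Let $W_v$ consist of the vertices of this walk and of $Q_v$.
Using the same $z$ for $u$ and $v$ gives the coupling.
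Each trajectory is at most twice as likely as it is for the unconditioned walk.
By symmetry of the walk, the probabilities of visiting a given vertex $r$, summed over all starting points $y$, total at most $2(h'+1)$.
The two bounds now follow from Claim 1.
$\Box$
\medskip

An {\it item} is an edge of $H$ or an entry of the list; there are at most $\theta N$ items.
For an item $i$ with ends $a,b$, we define the following.
\begin{itemize}
\item For a vertex $r$, let $\rho_i(r)=\Pr(r\in W_a)+\Pr(r\in W_b)$.
\item For a set $C$, let $\sigma_i(C)=\Pr(W_a\cap C\ne\emptyset)+\Pr(W_b\cap C\ne\emptyset)$.
\item For an item $i'$, let $\kappa(i,i')=\sum_r\rho_i(r)\rho_{i'}(r)$.
\end{itemize}
By (H1) and Claim 2, $\sum_i\rho_i(r)\le2\theta\ell$ and $\sum_r\rho_i(r)\le2\ell$.
Hence $\sum_i\sigma_i(C)\le2\theta\ell|C|$ and $\sum_{i'}\kappa(i,i')\le4\theta\ell^2$.
Say that $i$ and $i'$ are {\it close} if $i=i'$ or $\kappa(i,i')>\theta^{-2}$.
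Each item is close to at most $\Delta=4\theta^3\ell^2+1$ items.
Let
$$p=4\Delta^2\theta^{2c_1+1}/D\qquad\text{and}\qquad\gamma=2^{-20}.$$
Note that $p=\theta^{O(1)}/D$.

\medskip\noindent{\bf Claim 3:} There is a set $I$ of items such that
\begin{itemize}
\item[(S1)] $\sum_{i'\in I-\{i\}}\kappa(i,i')\le1/8$ for every $i\in I$,
\item[(S2)] $\sum_{i\in I}\sigma_i(C)\le\gamma j$ for every $(C,j)\in\C$,
\item[(S3)] for every union $U$ of classes, $I$ contains at least $p|\delta(U)|/(4\Delta^2)$ edges of $\delta(U)$ and at most $6p\theta|\delta(U)|$ pairs separated by $U$, and
\item[(S4)] $I$ contains at least $pk/(4\Delta^2)$ pairs.
\end{itemize}

\noindent{\bf Proof of Claim 3:}
Mark each item independently with probability $p$.
Let $I$ consist of the marked items that are close to no other marked item.

Fix $i$.
The sum of $\kappa(i,i')$ over the marked items $i'$ not close to $i$ has mean at most $4\theta\ell^2p\le1/48$, and its terms are at most $\theta^{-2}$.
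So (S1) fails with probability at most $\theta N2^{-\theta^2/8}$.

Fix $(C,j)\in\C$.
By (H4), the sum of $\sigma_i(C)$ over the marked items has mean at most $\theta^{O(1)}D^{-\varepsilon}j$, and its terms are at most 2.
So it exceeds $\gamma j$ with probability at most $(\theta^{O(1)}D^{-\varepsilon})^{\gamma j/2}\le256^{-j}$.
Hence (S2) fails with probability at most $\sum_{j\ge2}4^{-j}=1/12$.

Among any $t$ items we can greedily choose at least $t/\Delta^2$ so that no item is close to two of them.
The chosen items belong to $I$ independently, each with probability at least $p(1-p)^\Delta\ge p/2$.
So $I$ contains at least $pt/(4\Delta^2)$ of the $t$ items, except with probability $\exp(-pt/(16\Delta^2))$.
Taking the $k>D^2$ pairs shows that (S4) fails with probability at most $e^{-\theta}$.

By this estimate and (H3), a given union $U$ of classes violates (S3) with probability at most $2\exp(-p|\delta(U)|/(16\Delta^2))$.
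If $U\ne\emptyset,V(H)$, then $|\delta(U)|\ge D/\theta$ by (H2).
Apply Theorem \ref{karger} to the graph obtained by identifying each class to a vertex, and group its edge-cuts according to the value $s=\lfloor|\delta(U)|\theta/D\rfloor$.
Then (S3) fails with probability at most
$$\sum_{s\ge1}2^{2\theta(s+1)}\cdot2e^{-s\theta^2/4}.$$
The four failure probabilities sum to less than 1.
$\Box$
\medskip

Let $\Gamma$ be the graph whose vertices are the classes and whose edges are the edges in $I$, with the pairs in $I$ as its list.
It has at most $2^{2\theta}$ vertices, edges and pairs.
By (S3), it is a single vertex or is $\theta^{2c_1}$-edge-connected, and each of its edge-cuts separates at most $24\theta\Delta^2$ pairs per edge.
By (S4) and Theorems \ref{flowcut} and \ref{rz}, $\Gamma$ has edge-disjoint paths joining at least $k/(\theta^{O(1)}D)\ge k/D^2$ pairs.
Call these paths {\it routes}.

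Consider the route for a pair $(b_0,a_{q+1})$.
Its edges, in order, are edges $a_1b_1,\dots,a_qb_q$ of $H$ such that $b_{s-1}$ and $a_s$ lie in the same class for $1\le s\le q+1$.
Each $(b_{s-1},a_s)$ is a {\it task} of the route.
The {\it items of the route} are its pair and its edges.
Different routes have no common item, and each end of each item is used by at most one task.

Independently for each task $t=(u,v)$, let $Y_t=W_u\cup W_v$, with the coupling from Claim 2.
Declare tasks of different routes to be rivals.
If $u$ and $v$ are ends of the items $i_1$ and $i_2$ of the route of $t$, then by (S1),
$$\sum_{t'\text{ a rival of }t}\Pr(Y_t\cap Y_{t'}\ne\emptyset)\le\sum_{i'\in I-\{i_1,i_2\}}\big(\kappa(i_1,i')+\kappa(i_2,i')\big)\le\frac14.$$
So Lemma \ref{local} applies; let $\E$ be the event defined there.

For $(C,j)\in\C$, (S2) gives $\sum_t\Pr(Y_t\cap C\ne\emptyset)\le\gamma j$.
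Let $s=\lfloor j/2\rfloor+1$.
Conditioned on $\E$, the probability that some $s$ of the sets $Y_t$ meet $C$ is at most
$$2^s\,\frac{(\gamma j)^s}{s!}\le(4e\gamma)^{j/2}\le256^{-j}.$$
By (H4), there is an outcome in $\E$ in which each $C$ meets at most $j/2$ of the sets $Y_t$.
For each route, the union of its sets $Y_t$ induces a connected subgraph containing its pair, and these unions are disjoint.
Choosing a path in each of them proves the lemma.
\end{proof}

\section{Routing in 3-edge-cut free graphs}\label{sec:main}

Let $n$ be sufficiently large.
Let $\varepsilon$ be the constant from Lemma \ref{thorns}, and let $c_2$ be given by Lemma \ref{routing} for this $\varepsilon$.
We fix the parameters
$$\lambda=\lceil\log n\rceil,\qquad\alpha=\frac1{64\lambda^2},\qquad\theta=\big\lceil(12\lambda/\alpha)^{1/\varepsilon}\big\rceil,\qquad D=\theta^{c_2},\qquad\Lambda=\frac{2D}{\alpha}.$$
Then $D=(\log n)^{O(1)}$.
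Since $\varepsilon\le1/5$, we have $\theta\ge48\lambda/\alpha^2$.
Lemma \ref{partition} applies with this $\alpha$ to any network with between 1 and $2n$ ports.

\begin{lemma}\label{linked}
Let $J$ be a connected, $\alpha$-linked, 3-cut free network with $2|E(J)|+|\pi(J)|\le2n$.
Then every pairing with $k\ge1$ pairs has a routable subset with at least $k/D^2$ pairs.
\end{lemma}

\begin{proof}
Suppose that $J\langle A\rangle$ is universal and $|A|\ge2$.
Identifying $A$ to a vertex preserves the hypotheses, and any pairing that is routable afterwards is routable in $J$.
So we may assume that $J$ is reduced.

A {\it cell} is a set $S\subseteq V(J)$ such that $J[S]$ is connected and at least one of the following holds:
\begin{itemize}
\item $|\partial(S)|<\theta$;
\item $|S|=1$;
\item $J\langle S\rangle$ is $(\alpha,\lambda)$-linked and $|\partial(S)|\le\Lambda$.
\end{itemize}
A cell is {\it small} if $|\partial(S)|<\theta$ and {\it large} otherwise.
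Choose a partition of $V(J)$ into cells with $\sum_S|\partial(S)|$ minimum.
By Statement 2 of Lemma \ref{partition} and the minimality, every union $A$ of these cells with $|\partial(A)|\le\Lambda$ satisfies
\begin{equation}\label{minimal}
\sum_{S\subseteq A}|\partial(S)|\le\frac{4\lambda}{\alpha}\,|\partial(A)|.
\end{equation}

We construct a graph $H$ as follows.
\begin{itemize}
\item Each small cell is represented by one vertex.
\item Each large cell $S$ is represented by vertices $(S,f)$, one for each $f\in\partial(S)$.
On them we place an expander: a graph of maximum degree bounded by an absolute constant, in which every set containing at most half of the vertices has at least as many leaving edges as vertices.
\item Each edge $f$ of $J$ between two cells gives an edge of $H$ between their representatives, using $(S,f)$ when the cell $S$ is large.
\end{itemize}
In the same way each port of $J$ is located at a vertex of $H$, so the pairing gives a list of $k$ pairs in $H$.
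The graph $H$ has at most $2n\le2^\theta$ vertices and satisfies (H1).

\medskip\noindent{\bf Claim 1:} $H$ satisfies (H2) and (H3).

\noindent{\bf Proof of Claim 1:}
Let $U\subseteq V(H)$ and $d=|\delta(U)|$.
Let $A$ be the union of the cells that have more than half of their representatives in $U$, and let $U'$ be the set of representatives of these cells.
The number of vertices in which $U$ and $U'$ differ is at most the number of expander edges in $\delta(U)$.
Apart from expander edges, each such vertex carries exactly one edge or port.
Hence $|\delta(A)|\le d$ in $J$.

Let $A'$ be one of $A,\bar A$ with the smaller number of ports.
Then $|\pi(A')|\le d/\alpha$.
So one of $U,\bar U$ carries at most $d/\alpha+d\le\theta d$ ports, which gives (H3).
If $d<D$, then $|\partial(A')|\le2d/\alpha\le\Lambda$.
By (\ref{minimal}), the cells in $A'$ have at most $8\lambda d/\alpha^2$ representatives.
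So one of $U,\bar U$ has at most $8\lambda d/\alpha^2+d\le\theta d$ vertices, which gives (H2).
$\Box$
\medskip

Apply Lemma \ref{constraints} to $J\langle S\rangle$ for every large cell $S$ with $|S|\ge2$.
Identify $f\in\partial(S)$ with the vertex $(S,f)$, and let $\C$ be the set of all resulting constraints.
Each $(C,j)\in\C$ has $j\ge\lambda$ and
$$|C|\le24\Lambda^{1-\varepsilon}j/\alpha\le\theta D^{1-\varepsilon}j.$$
For each $j\ge\lambda$ there are at most $4n\cdot16^j\le64^j$ constraints.
So (H4) holds, and Lemma \ref{routing} gives vertex-disjoint paths in $H$ for at least $k/D^2$ pairs.

Each of these paths projects to a walk in the graph obtained from $J$ by contracting the cells.
Shorten each walk to a path.
The resulting paths are edge-disjoint.
At every cell $S$ that it visits, such a path uses exactly two elements of $\partial(S)$, counting its own ports.
So the paths define a pairing in $J\langle S\rangle$, and it remains to show that this pairing is routable.

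This is trivial if $|S|=1$.
If $S$ is small, then at most one path visits it, and $J[S]$ is connected.
Otherwise, let $F\subseteq\partial(S)$ be the set of elements used.
If a path uses $f\in F$, then the corresponding path of $H$ contains $(S,f)$.
Hence $|F\cap C|\le2\cdot j/2=j$ for each constraint $(C,j)$ of $S$, and Lemma \ref{constraints} gives the routing.
Combining the routings in the cells with the edges between cells proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\nu^*>0$, then $\nu\ge1$, and always $\nu^*\le n$.
So by increasing $c$ we may assume that $n$ is large and $\nu^*\ge8$.

Take an optimal fractional routing.
As in \cite{rt}, independently for each entry choose at most one path, each path being chosen with probability equal to its weight.
With probability at least $1-1/e-1/n>0$, we obtain paths for $k_0\ge\nu^*/2$ entries such that each edge lies on at most $2\lambda$ of them.
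Attach a port at each end of each of these paths.
This makes $G$ a 3-cut free network with $2k_0$ ports.

Partition it by Statement 1 of Lemma \ref{partition}.
The number of edges between different parts is at most
$$8\alpha k_0\log(2k_0)\le16\alpha\lambda k_0=\frac{k_0}{4\lambda}.$$
So at least $k_0/2$ of the chosen paths lie within single parts.
For each part $S$ containing such a path, apply Lemma \ref{linked} to $G\langle S\rangle$ and the pairs of ports of these paths.
The parts are disjoint, so $\nu\ge k_0/(2D^2)\ge\nu^*/(4D^2)$.
\end{proof}

\section{Simple byproducts}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{multicut}]
We may assume that $G$ has an edge.
List each pair $|E(G)|$ times.
For the new list, $\nu^*$ is the maximum value of a multicommodity flow between the original pairs with unit edge capacities.
Garg, Vazirani and Yannakakis \cite{gvy1} proved that this value is $\Omega(\tau/\log(k+1))$.
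The new instance has size at most $n^2$, so the result follows from Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{clique}]
Let $t=|T|$.
We may assume that $t>(\log n)^c$, as otherwise $s=1$ suffices.
Every vertex of $T$ has degree at least $t-1$, so $\binom t2\le n$.
List all pairs of distinct vertices of $T$.
By Theorems \ref{flowcut} and \ref{main}, at least $t^2/(\log n)^{O(1)}$ of them can be joined by edge-disjoint paths.
These pairs form a simple graph on $T$, which has a subgraph of minimum degree at least $t/(\log n)^{O(1)}$.
Every simple graph of minimum degree at least $200s$ contains a $K_s$-immersion \cite{ddfmms}.
Replacing each edge of this immersion by its path in $G$ gives the required immersion.
\end{proof}

\end{document}
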